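# FAMILIES OF CURVES WITH THIN MONODROMY

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $g$ we construct a one-parameter family of curves of genus $g$ whose monodromy group is 1) Zariski dense in $Sp(2g)$ and 2) free, hence of infinite index in $Sp(2g,\mathbb Z)$. This answers a question of Katz and Sarnak.

## §0. Introduction

Let $\{C_t\}_{t\in B}$ be an algebraic family of smooth projective curves of genus $g\ge2$ over a smooth complex curve $B$. Let $\rho:\pi_1(B)\to Sp(2g,\mathbb Z)$ be its monodromy on $H^1(C_t,\mathbb Z)$, and put $\Gamma=\rho(\pi_1(B))$. The group $\Gamma$ is called *arithmetic* if it has finite index in the integer points of its Zariski closure, and *thin* otherwise [S]. Katz and Sarnak looked for a family for which $\Gamma$ is thin and Zariski dense in $Sp(2g)$. They found none, and asked whether one exists [K].

The general problem of arithmeticity of monodromy goes back to Griffiths and Schmid [GS]. Many Zariski dense monodromy groups are known to be arithmetic (see for example [A], [SV]). Thin ones were found by Deligne and Mostow [DM], Nori [N] and McMullen [M], but their Zariski closures are not the full symplectic group. The thin groups of Fuchs, Meiri and Sarnak [FMS] are orthogonal. The closest earlier result is that of Brav and Thomas [BT], who used ping-pong to exhibit thin Zariski dense monodromy groups in $Sp(4,\mathbb Z)$. More hypergeometric examples in $Sp(4)$ and $Sp(6)$ are given in [BDN] and [RTTW]. The local systems of [BT] come from Calabi–Yau threefolds. As Katz points out, they cannot come from curves, because they have a local monodromy with a Jordan block of size 4.

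We show that the answer is yes. From now on $B=\mathbb P^1-\{0,1,\infty\}$. A loop in $B$ is *peripheral* if it is freely homotopic to a power of a small loop around a puncture.

**Theorem 0.1.** *For every sufficiently large $g$ there are polynomials $P,Q$ of degree $2g+2$ over a number field such that*
$$C_t:\quad y^2=P(x)-tQ(x),\qquad t\in B,$$
*is a smooth family of curves of genus $g$ with the following properties.*

1. *If $\gamma$ is not peripheral, then $\rho(\gamma)$ has an eigenvalue of modulus $>1$.*
2. *$\rho$ is injective, so $\Gamma$ is free of rank 2.*
3. *$\Gamma$ is Zariski dense in $Sp(2g)$ and has infinite index in $Sp(2g,\mathbb Z)$.*

We use ping-pong with a growing norm, as in Hamidi-Tehrani's work on groups generated by Dehn twists [H, Lemma 1.3 and §4]. He records a curve by its intersection numbers with a few fixed curves, defines the ping-pong sets by inequalities among these numbers, and shows that a norm grows at every move. This rules out relations and unexpected periodic points at once. On the torus he uses three intersection numbers, one of which is the sum of the other two.

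To see the analogy here, suppose that $P/Q$ is branched only over $0,1,\infty$. Then a cohomology class on $C_t$ can be recorded by three *vectors* of algebraic intersection numbers whose sum is zero. If $P$, $Q$ and $P-Q$ are all squares, then $C_t$ covers the Legendre elliptic curve, and constant vectors reproduce the game on the torus. In that case $\Gamma$ is free but not Zariski dense. We spoil the squares at four points, placed at the far end of a long tube. This destroys the elliptic quotient, and the intersection numbers can now cancel. But so little is lost through the tube that the norm still grows. Theorem 3.4 gives the general criterion.

We have not computed how large $g$ must be, and our argument says nothing about small genus.

**Question 0.2.** *What is the least genus of a family with thin Zariski dense monodromy? Is it 2?*

In §1 we set up notation and prove the form of ping-pong that we need. In §2 we compute how intersection numbers change along a loop. In §3 we prove the criterion for freeness. §4 contains the example that gives Theorem 0.1.

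## §1. Basics

Let $R=P/Q:\mathbb P^1\to\mathbb P^1$ be a rational function of even degree $d\ge4$, in lowest terms, branched only over $0,1,\infty$. We choose the coordinate $x$ so that $R(\infty)\in B$. Then $P,Q$ and $P-Q$ have degree $d$. The curve $C_t:y^2=P-tQ$ is the double cover of $\mathbb P^1$ branched at the $d$ points of $R^{-1}(t)$. So these curves form a smooth family of genus $d/2-1$ over $B$.

Assume that all ramification indices of $R$ are at most $M$. The letter $C$ without a subscript denotes positive constants that depend only on $M$.

Put $z=R(x)$ and $F=Q^3/(P(P-Q))$. Then
$$P-tQ=z(z-1)(z-t)\,F. \tag{1}$$
Let $Y$ be the double cover of the $x$-line defined by $\sqrt F$ (two copies of the line if $F$ is a square). It does not depend on $t$. It is branched exactly at the points of $R^{-1}\{0,1,\infty\}$ with odd ramification index. Over $B$, the map $z:Y\to\mathbb P^1$ is a covering of degree $2d$.

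Cut $B$ into two open half-planes along
$$I_1=(-\infty,0),\qquad I_2=(1,\infty),\qquad I_3=(0,1).$$
Let $U$ be the space of real functions on the $2d$ lifts of $I_3$ to $Y$ which are odd under $\sqrt F\mapsto-\sqrt F$. Choosing one lift in each pair identifies $U$ with Euclidean $\mathbb R^d$. Each lift of a half-plane is adjacent to exactly one lift of $I_3$. So $U$ is also the space of odd functions on the lifts of either half-plane.

Passing from the upper to the lower half-plane across $I_i$ now defines a signed permutation matrix $\tau_i$ on $U$, and $\tau_3=1$. For $i\neq j$, the matrix $\tau_i^{-1}\tau_j$ is a local monodromy around the common endpoint of $I_i$ and $I_j$. Its order therefore divides $2\cdot M!$.

Define a seminorm on $U$ by
$$[u]^2=|\tau_1u-u|^2+|\tau_2u-u|^2 .$$
Let $\lambda_1\le\lambda_2$ be the two smallest eigenvalues of this quadratic form, and let $e$ be a unit eigenvector for $\lambda_1$. Notice that $\lambda_2\le8$ and $[u]\le3|u|$. Call a matrix *short* if it is a product of at most $4\cdot M!$ of the $\tau_i^{\pm1}$.

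**Lemma 1.1.** *Let $u\in U$ and let $T$ be short.*

1. $|Tu-u|\le C[u]$ *and* $C^{-1}[u]\le[Tu]\le C[u]$.
2. $|\langle Tu-u,e\rangle|\le C\sqrt{\lambda_1}\,[u]$.
3. $\lambda_2\big(|u|^2-\langle u,e\rangle^2\big)\le[u]^2$.
4. *Let $(\sigma_1,\sigma_2,\sigma_3)$ be $(\tau_1,\tau_2,\tau_3)$ or $(\tau_1^{-1},\tau_2^{-1},\tau_3^{-1})$, and let $\{i,j,k\}=\{1,2,3\}$. Then* $[u]\le C(|\sigma_iu-\sigma_ju|+|\sigma_iu-\sigma_ku|)$.

*Proof.* For orthogonal $T_1,T_2$ we have $|T_1T_2u-u|\le|T_1u-u|+|T_2u-u|$. Also $[Tu]\le[u]+3|Tu-u|$, and $T^{-1}$ is short. This gives (1).

For (2), first let $T=\tau_i^{\pm1}$, and let $\bar e$ be the average of $e$ over the finite group $\langle T\rangle$. Then $|e-\bar e|\le C[e]=C\sqrt{\lambda_1}$, and $\bar e$ is orthogonal to $Tu-u$. Hence
$$|\langle Tu-u,e\rangle|=|\langle Tu-u,e-\bar e\rangle|\le C\sqrt{\lambda_1}\,[u].$$
The general case follows by telescoping and (1).

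Part (3) follows by diagonalizing the form. Part (4) holds because $\sigma_3u=u$ and $|\tau_i^{-1}u-u|=|\tau_iu-u|$. ♠

In the next lemma one should think of $N$ as the squared length of a vector, and of $\mu$ as its component along $e$. The ping-pong set is the cone $N\le2\mu^2$.

**Lemma 1.2** (Ping-pong with a leak; PPWL). *Let $A\ge4$, $0<\lambda_2\le 8$ and $0\le\lambda_1\le\lambda_2/(36A^3)$. Let $\mu,\mu'$ and $N\ge N'\ge0$ be real numbers, and put $\delta=N-N'$. Assume that*
$$|\mu'-\mu|\le A\sqrt{\lambda_1\delta},\qquad \lambda_2(N-\mu^2)\le A\delta .$$
*If $N\le2\mu^2$, then $N'\le2\mu'^2$ and $|\mu'|\ge\frac23|\mu|$.*

*Proof.* Put $D=2\mu^2-N\ge0$. We have
$$2\mu'^2\ge2\mu^2-4A|\mu|\sqrt{\lambda_1\delta}\ge2\mu^2-\delta/2-8A^2\lambda_1\mu^2 .$$
Since $\delta\ge\lambda_2(\mu^2-D)/A$, it follows that
$$\begin{aligned}2\mu'^2-N'&\ge D+\delta/2-8A^2\lambda_1\mu^2\\&\ge\Big(1-\frac{\lambda_2}{2A}\Big)D+\Big(\frac{\lambda_2}{2A}-8A^2\lambda_1\Big)\mu^2\ \ge\ 0.\end{aligned}$$
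Finally $\delta\le N\le2\mu^2$ and $2A^2\lambda_1\le1/9$, so $|\mu'-\mu|\le|\mu|/3$. ♠

For Zariski density we will use two known theorems.

**Theorem 1.3** (Jordan; see [W, Theorem 13.9]). *A primitive subgroup of $S_d$ which contains a cycle of prime length $p\le d-3$ contains $A_d$.*

**Theorem 1.4** (Zarhin [Z]). *Let $E$ be a number field, and let $f\in E[x]$ be irreducible of degree $d\ge5$ with Galois group $S_d$ or $A_d$. Let $V_2$ be the rational 2-adic Tate module of the Jacobian of $y^2=f(x)$. Then the Lie algebra of the image of $\mathrm{Gal}(\bar E/E)$ in $GL(V_2)$ is $\mathbb Q_2\,\mathrm{Id}\oplus\mathfrak{sp}(V_2)$.*

## §2. Intersection numbers along a loop

Let $\Sigma_t\subset C_t$ be the finite set lying over $z\in\{0,1,\infty\}$. These sets form an unbranched covering of $B$. Let $W_t$ be the part of $H^1(C_t,\Sigma_t;\mathbb R)$ which is odd under $y\mapsto-y$. The spaces $W_t$ form a local system on $B$.

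The kernel of $W_t\to H^1(C_t,\mathbb R)$ comes from $H^0(\Sigma_t,\mathbb R)$, so it has finite monodromy. Therefore *if a loop has an eigenvalue of modulus $>1$ on $W_t$, it has one on $H^1(C_t,\mathbb R)$.*

Suppose $t$ is not real, and let $\Delta$ be the half-plane not containing $t$. Choose a branch of $\eta=\sqrt{z(z-1)(z-t)}$ on $\Delta$. By (1), the formula $y=\eta\sqrt F$ identifies the lifts of $\Delta$ to $C_t$ with its lifts to $Y$. Each lift is a triangle with vertices in $\Sigma_t$ and one side over each $I_i$. We orient the sides by increasing $z$.

Evaluating a class in $W_t$ on the sides over $I_i$ gives a vector $p_i\in U$. Its entries are the algebraic intersection numbers of the dual cycle with these sides. Changing the branch of $\eta$ changes the signs of all three $p_i$. Such a common sign does not affect growth, and we will ignore it.

**Lemma 2.1.**

1. *The vectors $p_i$ identify $W_t$ with $\{(p_1,p_2,p_3)\in U^3 : p_1+p_2+p_3=0\}$.*
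2. *Let $\{i,j,k\}=\{1,2,3\}$. When $t$ crosses $I_k$, parallel transport is given, up to a common sign, by*
$$p_i'=\sigma_ip_i,\qquad p_j'=-\sigma_jp_j,\qquad p_k'=-p_i'-p_j'.$$
*Here $\sigma=\tau$ if $\Delta$ was the upper half-plane before the crossing, and $\sigma=\tau^{-1}$ otherwise.*

*Proof.* The lifts of the $I_i$ cut $C_t$ into $2d$ triangles over $\Delta$ and $d$ hexagons over the other half-plane. This is a cell structure with vertex set $\Sigma_t$. The involution rotates each hexagon, so odd 2-cochains vanish on the hexagons. Hence the odd part of the relative cochain complex is the map $U^3\to U$, $(p_i)\mapsto\pm\sum p_i$, in degrees 1 and 2. This proves (1).

While $t$ crosses $I_k$, the lifts of $I_i$ and $I_j$ move continuously, so a parallel class keeps its values on them. It remains to label these lifts from the opposite half-plane. On $Y$, this relabeling is $\sigma_i$ for $I_i$ and $\sigma_j$ for $I_j$. The continuations of $\eta$ across $I_i$ and across $I_j$ differ by the monodromy of $\eta$ around the common endpoint of these intervals, which is $-1$. This proves (2). ♠

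A non-trivial loop $\gamma$ in $B$ is described, up to free homotopy, by the periodic sequence of indices of the intervals it crosses, with consecutive terms distinct. If only two indices occur, $\gamma$ is peripheral. Assume that all three occur. Then the sequence is covered by maximal runs in which two indices alternate, and consecutive runs overlap in one term. A *syllable* is such a run with its last term removed. The syllables partition the sequence.

Consider a syllable $k,j,k,j,\dots$ of length $K\ge1$. Let $i$ be the index which precedes it, so that $\{i,j,k\}=\{1,2,3\}$, and let $\sigma$ belong to its first crossing. We call $(i,j,k,\sigma)$ the *type* of the syllable. At its start we record a class by the pair
$$(p,q)=(p_j,-p_i).$$

**Lemma 2.2.** *Put $(b_r,c_r)=(\sigma_i,\sigma_j)$ for $r$ odd and $(b_r,c_r)=(1,\sigma_k^{-1})$ for $r$ even. At the start of the next syllable the class is recorded, up to sign, by*
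$$p'=b_Kq,\qquad q'=c_K\cdots c_1\,p+\sum_{r=1}^Kc_K\cdots c_{r+1}b_r\,q .$$
*The matrices $b_K$, $c_K\cdots c_1$ and $c_K\cdots c_{r+1}b_r$ are short.*

*Proof.* Put $q_0=p$ and $q_r=c_rq_{r-1}+b_rq$. Successive crossings use $\sigma$ and $\sigma^{-1}$ alternately. By Lemma 2.1 and induction, after $r$ crossings the vector on $I_i$ is $b_rq$ and the vector on the interval just crossed is $-q_r$. For $r=K$, these two intervals play the roles of $I_j$ and $I_i$, respectively, in the next syllable. The last assertion holds because the order of $\sigma_k^{-1}\sigma_j$ divides $2\cdot M!$. ♠

**2.3 Remark.** Lemma 2.1 is a description of Katz's middle convolution with parameter $-1$; see [DR] for the usual matrices. It also describes the Kontsevich–Zorich cocycle of a cover of the pillowcase. If all $\tau_i$ are replaced by 1, Lemma 2.2 becomes $(p,q)\mapsto(q,p+Kq)$, the rule for intersection numbers under a $K$-fold Dehn twist on the torus.

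## §3. Families with free monodromy

We compare the vectors $(p,q)$ with the corresponding numbers on the torus. Let $0<m\le n$, and for a syllable of length $K$ put
$$m'=n,\qquad n'=m+Kn .$$
Write $(p,q)=(mu,nw)$ and $(p',q')=(m'u',n'w')$. Set
$$x_0=c_K\cdots c_1u,\qquad x_r=c_K\cdots c_{r+1}b_rw\quad(1\le r\le K).$$
Give $x_0$ the weight $m/n'$ and every other $x_r$ the weight $n/n'$. Lemma 2.2 says that $u'=x_K$ and that $w'$ is the weighted mean of the $x_r$. Their variance is
$$V=\frac m{n'}|x_0-w'|^2+\frac n{n'}\sum_{r=1}^K|x_r-w'|^2=\frac m{n'}|u|^2+\frac{Kn}{n'}|w|^2-|w'|^2. \tag{2}$$
Since the $c_r$ are orthogonal,
$$|x_r-x_{r+1}|=\begin{cases}|\sigma_ju-\sigma_iw| & r=0,\\ |\sigma_iw-\sigma_kw| & r\text{ odd},\\ |\sigma_iw-\sigma_jw| & r>0\text{ even}.\end{cases} \tag{3}$$

**Lemma 3.1.**

1. $[w']\le C([w]+\sqrt V)$ *and* $[w]\le C([w']+\sqrt V)$.
2. *If $K\ge3$, then* $[w]\le C\sqrt V$.
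3. $\frac m{n'}|u-w|^2\le C(V+[w]^2)$.

*Proof.* The vectors $x_1,\dots,x_K$ have total weight at least $1/2$, so one of them is within $\sqrt{2V}$ of $w'$. It is the image of $w$ under a short matrix, and (1) follows from Lemma 1.1(1).

Let $K\ge3$. For each parity of $r$, the set $\{1,\dots,K\}$ contains at least $K/4$ disjoint pairs $\{r,r+1\}$. Each of $x_1,\dots,x_K$ has weight at least $1/(2K)$. By (3), both $|\sigma_iw-\sigma_kw|^2$ and $|\sigma_iw-\sigma_jw|^2$ are at most $16V$. Now Lemma 1.1(4) gives (2).

To prove (3), put $T=c_K\cdots c_1$, and take $r\ge1$ with $|x_r-w'|\le\sqrt{2V}$. Both $x_r$ and $Tw$ are within $C[w]$ of $w$. Hence
$$|u-w|=|x_0-Tw|\le|x_0-w'|+\sqrt{2V}+C[w],$$
and $\frac m{n'}|x_0-w'|^2\le V$. ♠

For one syllable of length 1 or 2 the variance need not control $[w]$. Three syllables are always enough.

**Lemma 3.2.** *Suppose three consecutive syllables carry $(u_0,w_0)$ to $(u_1,w_1)$, $(u_2,w_2)$ and $(u_3,w_3)$. Let $S$ be the sum of their variances. Then $[w_0],[w_1],[w_2]\le C\sqrt S$.*

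*Proof.* By Lemma 3.1(1) it is enough to bound one of the three numbers. By Lemma 3.1(2) we may assume that all three lengths are at most 2. Write $a\approx b$ for $|a-b|\le C\sqrt S$.

Let $(u,w)$ be the pair at the start of the second or the third syllable. Then $u$ is the vector $x_K$ of the preceding syllable, where it has weight at least $1/3$. So $u\approx w$. Moreover $m\ge n/3$, so in the present syllable all weights are at least $1/7$. Thus $x_0\approx x_1$, and (3) gives
$$\sigma_jw\approx\sigma_iw, \tag{4}$$
where $(i,j,k,\sigma)$ is the type of the present syllable.

Now let $(i,j,k,\sigma)$ be the type of the second syllable. If its length is 2, then $x_1\approx x_2$, so $\sigma_iw_1\approx\sigma_kw_1$ by (3). Together with (4) and Lemma 1.1(4), this bounds $[w_1]$.

If its length is 1, then $w_2\approx x_1=\sigma_iw_1\approx\sigma_jw_1$. Hence $\sigma_i^{-1}w_2\approx\sigma_j^{-1}w_2$. The third syllable has type $(k,i,j,\sigma^{-1})$, and for it (4) reads $\sigma_i^{-1}w_2\approx\sigma_k^{-1}w_2$. So Lemma 1.1(4) bounds $[w_2]$. ♠

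Now follow $L$ consecutive syllables, starting from $u_0=w_0=e$ and $m_0=n_0=1$. Let $u_h,w_h,m_h,n_h$ be the values after $h$ syllables, and let $V_h$ be the variance of the $h$-th syllable. Define numbers $\theta_h\in[0,1/2]$ backwards by
$$\theta_L=0,\qquad\theta_{h-1}=(1-\theta_h)\,m_{h-1}/n_h,$$
and put
$$v_h=\theta_hu_h+(1-\theta_h)w_h,\qquad \mu_h=\langle v_h,e\rangle,\qquad N_h=\theta_h|u_h|^2+(1-\theta_h)|w_h|^2 .$$
Since $|u_h|=|w_{h-1}|$, formula (2) gives
$$N_{h-1}-N_h=(1-\theta_h)V_h\ge V_h/2. \tag{5}$$

**Lemma 3.3.** *There is $A\ge4$, depending only on $M$, such that for $0\le h\le L-3$ and $\delta=N_h-N_{h+3}$,*
$$|\mu_{h+3}-\mu_h|\le A\sqrt{\lambda_1\delta},\qquad\lambda_2(N_h-\mu_h^2)\le A\delta .$$

*Proof.* Let $a\in\{h,h+1,h+2\}$. By (5) and Lemma 3.2, $[w_a]\le C\sqrt\delta$. Since $\theta_a\le m_a/n_{a+1}$, Lemma 3.1(3) gives
$$\theta_a|u_a-w_a|^2\le C\delta .$$
Consequently $\theta_a[u_a]\le[w_a]+3\theta_a|u_a-w_a|\le C\sqrt\delta$, and so $[v_a]\le C\sqrt\delta$.

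The vector $v_{a+1}$ is a convex combination of images of $u_a$ and $w_a$ under short matrices. The image of $u_a$ has weight $\theta_a$, and the images of $w_a$ have total weight $1-\theta_a$. By Lemma 1.1(2),
$$|\mu_{a+1}-\mu_a|\le C\sqrt{\lambda_1}\,(\theta_a[u_a]+[w_a])\le C\sqrt{\lambda_1\delta}.$$
Summing over $a$ proves the first inequality. For the second, notice that
$$N_h-\mu_h^2=\theta_h(1-\theta_h)|u_h-w_h|^2+\big(|v_h|^2-\langle v_h,e\rangle^2\big),$$
and use Lemma 1.1(3) and $\lambda_2\le8$. ♠

**Theorem 3.4.** *For every $M$ there is $\kappa>0$ with the following property. Let $R=P/Q$ be as in §1, with ramification indices at most $M$ and with $\lambda_1<\kappa\lambda_2$. Let $\rho$ be the monodromy of $y^2=P-tQ$. Then $\rho(\gamma)$ has an eigenvalue of modulus $>1$ for every non-peripheral $\gamma$, and $\rho$ is injective.*

*Proof.* Take $\kappa=1/(36A^3)$. Let $\gamma$ be non-peripheral, based at the start of a syllable. Apply the construction above to the $L$ syllables of $\gamma^{3a}$, where $a\geq1$. Then $L$ is divisible by 3 and $L\ge3a$.

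We have $N_0=\mu_0=1$. By Lemma 3.3, PPWL applies to each block of three syllables in turn, and it gives $|\mu_L|\ge(2/3)^{L/3}$. On the other hand $n_{h+3}\ge3n_h$. Since $\theta_L=0$,
$$|n_Lw_L|\ge n_L|\mu_L|\ge2^{L/3}\ge2^a .$$
So the images of the fixed class $(p,q)=(e,e)$ under $\gamma^{3a}$ grow exponentially with $a$. Hence $\gamma$ has an eigenvalue of modulus $>1$ on $W_t$, and therefore on $H^1(C_t,\mathbb R)$.

It follows that every element of $\ker\rho$ is peripheral. A non-trivial normal subgroup of a free group of rank 2 is non-abelian, so it contains a non-trivial commutator. But non-trivial peripheral loops are non-zero in $H_1(B)$. Hence $\ker\rho=1$. ♠

## §4. Example: A cube with a stick

We recall the correspondence between graphs on the sphere and rational functions [LZ, Chapters 1 and 2]. A connected graph embedded in the sphere determines a rational function $R$, defined over a number field and branched only over $0,1,\infty$, for which the graph is $R^{-1}[0,1]$. The vertices lie over $0$, the midpoints of the edges over $1$, and one point of each face over $\infty$. The ramification indices are the degree of the vertex, 2, and the degree of the face, respectively.

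The components of $R^{-1}(I_3)$ are the half-edges, so $d$ is twice the number of edges. The monodromy group of $R$ is generated by two permutations of the half-edges: $\alpha$ rotates them around their vertices, and $\beta$ exchanges the two halves of each edge. Up to the signs of their entries, $\tau_1$ and $\tau_2$ are the matrices of $\alpha^{\pm1}$ and $\beta$.

Let $g$ be large. Let $s$ be the largest integer with $24s^2+s^{3/2}\le g$, and write
$$g=24s^2+16\ell+\nu,\qquad1\le\nu\le16 .$$
Then $\ell\sim s^{3/2}/16$ as $g\to\infty$. We build a graph in three steps.

1. Take the boundary of $[0,s]^3\cup\big([1,2]^2\times[s,s+\ell]\big)$, divided into unit squares. This graph has $12s^2+8\ell$ edges, and its vertices have degree 3, 4 or 5.
2. Replace each edge by two parallel edges bounding a bigon. Call the closed square face at the top of the stick the *tip*.
3. Inside the tip, attach a path of $\nu$ edges to one corner $v$. At the free end of the path attach a small loop.

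The result has $g+1$ edges. So $d=2g+2$, and $C_t$ has genus $g$. The vertex $v$ has degree 7, the vertex on the loop has degree 3, and all other vertices have degree 2, 6, 8 or 10. The two faces in the tip have degrees $1$ and $2\nu+5$, and all other faces have degree 2 or 4. Thus we may take $M=37$ for every $g$. The four points with odd ramification index all lie in the tip.

The next lemma uses the familiar fact that a thin neck produces one small eigenvalue.

**Lemma 4.1.** *$\lambda_1/\lambda_2\to0$ as $g\to\infty$.*

*Proof.* The complement of the tip is a disc over which $Y$ is unbranched. Choose one sheet of $Y$ over it, and use this sheet to pick the lifts of the half-edges in the disc. Then the entries of $\tau_1$ at vertices outside the tip, and the entries of $\tau_2$ at edges disjoint from the tip, carry no minus signs.

Give a vertex level $0$ if it is on the cube, level $h$ if it is at height $s+h$ on the stick, and level $\ell$ if it is in the tip. Define $\phi\in U$ to be $\max\{0,1-h/(\ell-1)\}$ on the half-edges at vertices of level $h$. Then $\tau_1\phi=\phi$. The vector $\tau_2\phi-\phi$ has $16(\ell-1)$ non-zero entries, each of modulus $1/(\ell-1)$. Since $|\phi|^2\ge s^2$,
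$$\lambda_1\le\frac{16}{s^2(\ell-1)}=O(s^{-7/2}).$$

Next fix a half-edge $a_0$ on the cube, and let $u\in U$ vanish at $a_0$. Suppose a shortest sequence of moves $\alpha^{\pm1},\beta$ from $a_0$ to a half-edge $a$ has length $D$. Each move changes the modulus of the entry of $u$ by at most the modulus of an entry of $\tau_1u-u$ or $\tau_2u-u$, and different moves use different entries. By Cauchy–Schwarz, $u(a)^2\le D[u]^2$.

There are $O(s^2)$ half-edges on the cube, and for them $D=O(s)$. There are $O(\ell)$ others, and for them $D=O(s+\ell)$. Summing, we get $|u|^2\le O(s^3)[u]^2$ on a hyperplane of $U$. By the minimax principle $\lambda_2^{-1}=O(s^3)$. Hence $\lambda_1/\lambda_2=O(s^{-1/2})$. ♠

**Lemma 4.2.** *The group $\langle\alpha,\beta\rangle$ contains $A_d$.*

*Proof.* The group is transitive because the graph is connected. The permutation $\alpha^{120}$ is a 7-cycle on the half-edges at $v$. By Theorem 1.3 it is enough to prove primitivity.

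Consider a system of blocks of size at least 2. A 7-cycle fixes every block, since otherwise it would move at least 14 points. So the half-edges at $v$ lie in one block $X$, and $\alpha X=X$. Two of these half-edges belong to the sides of a bigon. Their images under $\beta$ lie in $\beta X$, and $\alpha$ carries one of these images to the other. Hence $\alpha$ also fixes the block $\beta X$. By transitivity there are no blocks other than $X$ and $\beta X$.

Both blocks are fixed by $\alpha$, so the two halves of the loop lie in the same block. They are exchanged by $\beta$. Therefore $\beta X=X$, and there is only one block. ♠

*Proof of Theorem 0.1.* Parts (1) and (2) follow from Lemma 4.1 and Theorem 3.4 with $M=37$. A subgroup of finite index in $Sp(2g,\mathbb Z)$ contains $\mathbb Z^2$, so the free group $\Gamma$ has infinite index.

It remains to prove Zariski density. Let $P,Q\in E[x]$, where $E$ is a number field. By Lemma 4.2, the Galois group of $P-tQ$ over $E(t)$ is $A_d$ or $S_d$. By Hilbert's irreducibility theorem there is $t_0\in B(E)$ such that $P-t_0Q$ has degree $d$ and the same Galois group.

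Let $G\subset Sp(V_2)$ be the image of the geometric étale fundamental group of $B$, based at $t_0$. It is the 2-adic closure of $\Gamma$. The geometric fundamental group is normal in the fundamental group of $B$ over $E$, and the point $t_0$ maps $\mathrm{Gal}(\bar E/E)$ into the latter. So the Galois image in Theorem 1.4 normalizes $G$. By that theorem, the Lie algebra of $G$ is an ideal in the simple Lie algebra $\mathfrak{sp}(V_2)$. It is non-zero, since $G$ is compact and infinite. Hence $G$ is open in $Sp(V_2)$, and $\Gamma$ is Zariski dense. ♠

**4.3 Remark.** Step 3 cannot be left out. Without it $F$ is a square and $\lambda_1=0$. Theorem 3.4 still shows that $\Gamma$ is free. But by (1) the curve $C_t$ then covers $\eta^2=z(z-1)(z-t)$, so $\Gamma$ preserves a plane.
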